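\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}

\title[Flag singularities along partial sums]{Paraproducts with flag singularities along partial sums. A classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $n$-linear multipliers whose symbols are products of Mihlin symbols, each factor depending on the sums of the frequencies over the blocks of a set partition. For every $n$ and in every dimension, we prove that all such operators are bounded if and only if no partition splits two blocks of another, and we find the exact range of exponents in $(1,\infty]$. When the condition fails, the norm grows with the number of scales. The growth is polynomial if the blocks of two partitions form a cycle, and polylogarithmic otherwise. Muscalu's flag paraproducts of arbitrary complexity are a special case.
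\end{abstract}

\maketitle

\section{Introduction}

This article determines which products of classical symbols, evaluated at sums of disjoint sets of frequencies, are bounded multi-linear multipliers.

Let $\M(\R^D)$ be the class of functions $m$, smooth away from the origin, for which
\[
\|m\|_R:=\max_{|\beta|\le R}\ \sup_{\zeta\ne0}|\zeta|^{|\beta|}|\partial^\beta m(\zeta)|
\]
is finite for every $R$. Fix $n,d\ge1$ and write $e(t)=e^{2\pi it}$. A bounded function $m$ on $\R^{nd}$ acts on Schwartz functions on $\R^d$ by
\[
T_m(f_1,\dots,f_n)(x):=\int m(\xi)\widehat{f_1}(\xi_1)\cdots\widehat{f_n}(\xi_n)\,
e\big(x\cdot(\xi_1+\dots+\xi_n)\big)\,d\xi .
\]
Put $E=\{0,\dots,n\}$, $\xi_0=-(\xi_1+\dots+\xi_n)$, and $\xi(B)=\sum_{i\in B}\xi_i$ for $B\subseteq E$. By a \emph{partition} we always mean one with at least two blocks. For a partition $\tau$ of $E$ set
\[
\xi_\tau:=\big(\xi(B)\big)_{B\in\tau,\ 0\notin B}.
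\]
Given a finite nonempty family $\PP$ of partitions, with repetitions allowed, we consider the symbols
\begin{equation}\label{symbol}
m(\xi)=\prod_{\tau\in\PP}m_\tau(\xi_\tau),\qquad m_\tau\in\M(\R^{d(|\tau|-1)}).
\end{equation}
A single factor gives a Coifman--Meyer operator \cite{CM} applied to pointwise products of the inputs. For several factors we ask the following.\footnote{We write $X\lesssim Y$ if $X\le CY$, with $C$ independent of the functions, the symbols and the number of scales, and $X\sim Y$ if $X\lesssim Y\lesssim X$.}

\begin{question}\label{Q}
For which families $\PP$ and which exponents is there an $R$ such that
\begin{equation}\label{est}
\|T_m(f_1,\dots,f_n)\|_p\lesssim\prod_{\tau\in\PP}\|m_\tau\|_R\prod_{i=1}^n\|f_i\|_{p_i},
\qquad \frac1p=\sum_{i=1}^n\frac1{p_i},
\end{equation}
for all symbols \eqref{symbol}?
\end{question}

When every block not containing $0$ is a singleton, these operators are the paraproducts with flag singularities of Muscalu, and Question \ref{Q} is Question 1.1 of \cite{Mu1}. That paper treats $a(\xi_1,\xi_2)b(\xi_2,\xi_3)$, and Miyachi and Tomita \cite{MT} extended the tri-linear theory to Hardy spaces. Boundedness at arbitrary complexity is stated as an expectation in \cite{Mu1,Mu2}; the nested case is regarded as known in \cite{BZ}.

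Partial sums appear as soon as one iterates a normal form transformation. Germain, Masmoudi and Shatah \cite{GMS} met symbols such as $a(\xi_1+\xi_2,\xi_3)b(\xi_1,\xi_2,\xi_3)$ in this way and proved tri-linear estimates for them; see also \cite[Section 6]{Mu2}. Partial sums also produce unbounded operators. Muscalu, Tao and Thiele \cite{MTT} showed this for $\sgn(\xi_1+\xi_2)\sgn(\xi_2+\xi_3)$, and Kesler \cite[Section 3]{Ke} for $\sgn(\xi_1+\xi_2)a(\xi_2,\xi_3)$ with a suitable $a\in\M(\R^2)$. Our main theorem says that the configuration common to these two examples is the only obstruction.

\begin{definition}
A partition $\tau$ \emph{splits} a set $B$ if $B$ meets at least two blocks of $\tau$. The family $\PP$ is \emph{tame} if no member splits two blocks of another member.

Let $\G(\sigma,\tau)$ be the bipartite graph whose vertices are the blocks of $\sigma$ and the blocks of $\tau$, two blocks being joined when they intersect. The family $\PP$ is \emph{acyclic} if $\G(\sigma,\tau)$ is a forest for all $\sigma,\tau\in\PP$.

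Put $\alpha_i=1/p_i$ for $i\ge1$ and $\alpha_0=1-1/p$. The exponents are \emph{admissible} if $\sum_{i\in B}\alpha_i<1$ for every block $B$ of every member of $\PP$.
\end{definition}

Tame families are acyclic, because a cycle contains at least two split blocks on each side. For the block $B$ containing $0$, admissibility means that $p_i<\infty$ for some $i\notin B$.

\begin{theorem}\label{main}
\textup{(a)} Let $\PP$ be tame and $1<p_1,\dots,p_n\le\infty$. Then \eqref{est} holds if and only if the exponents are admissible.

\textup{(b)} If $\PP$ is not tame, there are symbols $m_\tau$, homogeneous of degree zero, for which $T_m$ is unbounded for every choice of exponents with $p<\infty$.
\end{theorem}

Part (a) includes the exponents with $p\le1$. Tameness is invariant under permutations of $E$, so the theorem also applies to all the adjoints of $T_m$.

Partitions with at most one non-singleton block form a tame family. Hence
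\[
\prod_{S}m_S\big((\xi_i)_{i\in S}\big),\qquad \emptyset\ne S\subseteq\{1,\dots,n\},
\]
satisfies \eqref{est} precisely when each set $S$ that occurs contains an index with $p_i<\infty$. This answers Question 1.1 of \cite{Mu1}, with all the $L^\infty$ estimates. The tame class is much larger. For example,
\[
m_1(\xi_1+\xi_2,\xi_3+\xi_4)\,m_2(\xi_1,\xi_2,\xi_3+\xi_4)\,m_3(\xi_1+\xi_2,\xi_3,\xi_4)
\]
is always bounded in the admissible range, while $m_1(\xi_1+\xi_2,\xi_3+\xi_4)\,m_2(\xi_1,\xi_2,\xi_3,\xi_4)$ can be unbounded. The proof of (b) also shows that the explicit symbol $\sgn(\xi_1+\xi_2)\,\xi_3/|\xi|$ on $\R^3$ satisfies no estimates.

Our second theorem measures the failure. Fix $1<p_1,\dots,p_n,p<\infty$ and a sufficiently large $R$. Let $C_N(\PP)$ be the supremum of the norms of $T_m$ when each factor satisfies $\|m_\tau\|_R\le1$ and is either identically $1$ or supported in $\{1\le|\zeta|\le2^N\}$.

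\begin{theorem}\label{growth}
For large $N$ the following hold.
\begin{itemize}
\item[(a)] If $\PP$ is tame, then $C_N(\PP)\sim1$.
\item[(b)] If $\PP$ is acyclic and not tame, then $\log N\lesssim C_N(\PP)\lesssim(\log N)^{n|\PP|}$.
\item[(c)] If $\PP$ is not acyclic, then $N\lesssim C_N(\PP)\lesssim N^{|\PP|}$.
\end{itemize}
\end{theorem}

In particular, a chain of successive refinements never loses more than a power of $\log N$. We do not determine the exact powers in (b) and (c). Nor do we treat singular subspaces that are not given by partitions, such as those of the bi-est operator \cite{MTT2}.

To prove Theorem \ref{main}(a) we fix the lowest scale that occurs in the product. The factors at that scale determine a partition, and tameness forces each remaining factor to act inside one of its blocks. We then argue by induction on the blocks. Expanding a high-frequency symbol in the low-frequency variables is an idea from \cite[Section 4]{Mu1}, and Hardy space methods were applied to flag paraproducts in \cite{MT}. The counterexamples use the divergence of $\sgn(x)/x$, as in \cite{MTT,Ke}, and the chirps of Fefferman \cite{Fe}.

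\section{Partitions}

The induction requires slightly more general notation. From now on $E$ is any set of at most $n+1$ indices with a distinguished \emph{root} $r$. The variables are $(\xi_i)_{i\ne r}$, we put $\xi_r=-\sum_{i\ne r}\xi_i$, and $\xi_\tau$ lists the sums over the blocks of $\tau$ other than the root block. By $|\xi_\tau|$ we mean the largest Euclidean norm of these sums. The common refinement of a family $\A$ is denoted by $\bigwedge\A$.

Each block $B$ of a partition receives a root $r_B\in B$, with $r_B=r$ if $r\in B$. If $\tau$ splits $B$, its restriction $\tau|B$ is a partition of the rooted set $B$. The vector $\xi_{\tau|B}$ involves only the $\xi_i$ with $i\in B\setminus\{r_B\}$.

\begin{lemma}\label{comb}
Let $\emptyset\ne\A\subseteq\PP$ and $\sigma=\bigwedge\A$.

\textup{(a)} If $\PP$ is acyclic, then $|\xi_\sigma|\sim\max_{\tau\in\A}|\xi_\tau|$.

\textup{(b)} If $\PP$ is tame, each $\tau\in\PP$ splits at most one block of $\sigma$. If it splits none, then $\xi_\tau=L\xi_\sigma$ for a linear map $L$. If it splits $B$, then
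\[
\xi_\tau=L'\xi_{\tau|B}+L\xi_\sigma
\]
with $L,L'$ linear and $L'$ injective. The family $\PP_B=\{\tau|B:\tau\in\PP\text{ splits }B\}$ is tame.
\end{lemma}

\begin{proof}
(a) Each $\xi_\tau$, $\tau\in\A$, is a linear function of $\xi_\sigma$. It suffices to show that $\xi_\sigma=0$ when all of them vanish. Write $\A=\A'\cup\{\tau\}$ and $\sigma'=\bigwedge\A'$. By induction on $|\A|$ we may assume $\xi_{\sigma'}=0$.

Label the edge $BC$ of $\G(\sigma',\tau)$ by $\xi(B\cap C)$. The labels at each vertex sum to zero. So if some label is nonzero, there is a cycle $B_1,C_1,\dots,B_t,C_t$, where $C_j$ meets $B_j$ and $B_{j+1}$. Choose $\tau'\in\A'$ separating $B_1$ from $B_2$, and let $B_j'\in\tau'$ contain $B_j$. In $\G(\tau',\tau)$ the distinct neighbours $B_1',B_2'$ of $C_1$ are joined by a walk that avoids $C_1$. This contradicts acyclicity.

(b) Suppose that $\tau$ splits two blocks of $\sigma$. Some $\tau'\in\A$ places them in different blocks, and $\tau$ splits both of those, a contradiction. The case in which no block is split is clear. If $\tau$ splits $B$, then for $C\in\tau$
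\[
\xi(C)=\xi(C\cap B)+\sum_{B'\in\sigma,\ B'\ne B,\ B'\subseteq C}\xi(B').
\]
For the block $C$ containing $r_B$, write $\xi(C\cap B)$ as $\xi(B)$ minus the entries of $\xi_{\tau|B}$. This gives $L$ and $L'$. The vectors $\xi_\sigma$ and $\xi_{\tau|B}$ can be prescribed independently, and $\xi_\sigma=\xi_\tau=0$ forces $\xi_{\tau|B}=0$. Thus $L'$ is injective. Finally, if $\tau|B$ split two blocks of $\tau'|B$, then $\tau$ would split two blocks of $\tau'$.
\end{proof}

Fix $\kappa\ge1$, depending only on $n$ and $d$, which bounds the constants in (a) and the norms of all the maps $L$, $L'$ and $(L')^{-1}$.

\section{Model operators}

The model operators are dyadic pieces of $T_m$, except that each factor may depend weakly on the lowest scale. This freedom is what allows the induction to close.

\begin{definition}\label{model}
Let $\Lambda\ge2$. For each $\tau\in\PP$ let $M_\tau^l$ and $M_\tau^{k,l}$, for integers $k\le l$, be smooth functions supported in $\{\Lambda^{-1}\le|\zeta|\le\Lambda\}$. Assume that they vanish for all but finitely many $l$, and that
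\[
\|M_\tau\|_R:=\sup_{k\le l}\Big(\|M_\tau^l\|_{C^R}+2^{l-k}\|M_\tau^{k,l}-M_\tau^l\|_{C^R}\Big)<\infty
\]
for every $R$. Let $T_k$ be the multiplier operator acting on $(f_i)_{i\ne r}$ with symbol
\begin{equation}\label{Tk}
\sum_{l\in\Z^{\PP},\ \min l=k}\ \prod_{\tau\in\PP}M_\tau^{k,l_\tau}(2^{-l_\tau}\xi_\tau).
\end{equation}
We call $T=(T_k)_{k\in\Z}$ a \emph{model family} of \emph{width} $\Lambda$ and \emph{size} $\|T\|_R=\prod_\tau\|M_\tau\|_R$.
\end{definition}

We also write $T_k$ for the function $T_k((f_i)_{i\ne r})$. Constants may depend on $\Lambda$, $\PP$, $d$ and the exponents.

\begin{theorem}\label{modelthm}
If $\PP$ is tame and the exponents $1<p_i\le\infty$ are admissible, then for some $R$
\[
\Big\|\sum_kT_k\Big\|_p\lesssim\|T\|_R\prod_{i\ne r}\|f_i\|_{p_i}.
\]
\end{theorem}

This implies the sufficiency in Theorem \ref{main}(a), and hence Theorem \ref{growth}(a). Indeed, take a smooth $\psi$ supported in $\{1/2\le|\zeta|\le2\}$ with $\sum_l\psi(2^{-l}\zeta)=1$ for $\zeta\ne0$. Put $M_\tau^{k,l}=M_\tau^l=m_\tau(2^l\cdot)\psi$ for $|l|\le N$, and zero otherwise. As $N\to\infty$, the sum $\sum_kT_k$ converges pointwise to $T_m(f_1,\dots,f_n)$, and Fatou's lemma applies.

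The operators that appear inside the blocks have the following form.

\begin{definition}
A \emph{tail} on a rooted set $B$, with \emph{gap} $h$, is a sequence $U=(U_k)$ of one of two kinds. If the family of partitions on $B$ is empty, then $U_k=\prod_{i\in B\setminus\{r_B\}}f_i$ and $\|U\|_R=1$. Otherwise
\begin{equation}\label{tail}
U_k=\sum_{j>h}\big(V_{k+j}+W^j_{k+j}\big),\qquad
\|U\|_R=\|V\|_R+\sup_j2^j\|W^j\|_R .
\end{equation}
Here $V$ is a model family on $B$, each $W^j$ is a sum of at most $|\PP|$ model families, and $\|W^j\|_R$ is the sum of their sizes.
\end{definition}

\section{Decomposition of the model operators}

A \emph{bump} is a Schwartz function $\phi$ on $\R^d$ with compactly supported Fourier transform. It is \emph{lacunary} if $\widehat\phi$ vanishes near the origin. We write $\phi_k(x)=2^{kd}\phi(2^kx)$. Given $\Lambda$, put
\[
\Lambda'=2\kappa\Lambda,\qquad c=\frac1{4\kappa\Lambda},\qquad c'=\frac1{4\kappa\Lambda'}.
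\]

\begin{proposition}\label{decomp}
Let $\PP$ be tame and let $T$ have width $\Lambda$. Then $T_k$ is a finite sum of series
\begin{equation}\label{series}
\sum_\nu\gamma_{\nu,k}\,G_{\nu,k}\,U_{\nu,B_0,k},\qquad
G_{\nu,k}=\prod_{B\in\sigma,\ B\ne B_0}\phi^{\nu,B}_k*\big(f_{r_B}U_{\nu,B,k}\big).
\end{equation}
In each series $\nu$ runs over a lattice, $\sigma=\bigwedge\A$ for a nonempty $\A\subseteq\PP$, and $B_0$ is the root block of $\sigma$. Moreover:
\begin{itemize}
\item[(i)] For each $B\in\sigma$, $U_{\nu,B}$ is a tail for $\PP_B$ of width $\Lambda'$ and gap $h$, where $4c\le c'2^h$.
\item[(ii)] The Fourier transform of $\phi^{\nu,B}$ is supported in a compact set $\omega_B$. These sets and their sum $\omega=\sum_{B\ne B_0}\omega_B$ lie in $\{|\xi|\le c'2^{h-1}\}$. Either two of the $\omega_B$ avoid the origin, or one does and $\dist(0,\omega)\ge2c$.
\item[(iii)] Each Schwartz seminorm of $\phi^{\nu,B}$ grows at most polynomially in $\nu$. The scalars $\gamma_{\nu,k}$ vanish outside a finite set of $k$, and for all $R',D$ there is $R$ such that
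\[
\sup_k|\gamma_{\nu,k}|\prod_{B\in\sigma}\|U_{\nu,B}\|_{R'}\lesssim(1+|\nu|)^{-D}\|T\|_R .
\]
\end{itemize}
The number of series, the gaps and the sets $\omega_B$ depend only on $\PP$, $\Lambda$, $n$ and $d$.
\end{proposition}

\begin{proof}
\emph{Step 1: the lowest scales.} Let $h_0$ be a large integer, depending on $\Lambda$, $n$ and $d$. Consider $l\in\Z^\PP$ with $\min l=k$. Among the intervals $(sh_0,(s+1)h_0]$, $0\le s<|\PP|$, at least one contains none of the numbers $l_\tau-k$. Take the least such $s$, and put
\[
h=(s+1)h_0,\qquad \A=\{\tau:l_\tau-k\le sh_0\}.
\]
This divides the range of summation in \eqref{Tk} into finitely many disjoint sets of the form
\[
l_\tau=k+j_\tau\quad(\tau\in\A),\qquad l_\tau>k+h\quad(\tau\notin\A),
\]
with fixed $0\le j_\tau\le sh_0$, at least one of which is zero. Fix one such set, and put $\sigma=\bigwedge\A$ and $\eta=2^{-k}\xi_\sigma=(\eta_B)_{B\ne B_0}$.

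By Lemma \ref{comb}(a), the product of the factors with $\tau\in\A$ is a smooth function $\Theta_k(\eta)$ supported in the annulus $a\le|\eta|\le b$, where
\[
a=(\kappa\Lambda)^{-1}=4c,\qquad b=\kappa\Lambda2^{sh_0}.
\]
Its $C^R$ norm is $\lesssim\prod_{\tau\in\A}\|M_\tau\|_R$. Since $2^{-h}b=\kappa\Lambda2^{-h_0}$, we can choose $h_0$ so that
\begin{equation}\label{gap}
3\kappa b\,2^{-h}\le(2\Lambda)^{-1},\qquad 4nb\le c'2^h .
\end{equation}

\emph{Step 2: the bumps.} Take a smooth partition of unity on $\R^d$ whose members have supports of diameter at most $\varepsilon=a/(10n)$. Multiply $\Theta_k$ by the resulting product partition of unity in $\eta$. Only finitely many products $\prod_B\theta_B(\eta_B)$ meet the annulus. Fix one, and let $\omega_B$ be the support of $\theta_B$.

All the $\omega_B$ lie in $\{|\xi|\le2b\}$, and one is at distance at least $a-\varepsilon$ from the origin. If no other one avoids the origin, then $\dist(0,\omega)\ge a-n\varepsilon\ge2c$. With \eqref{gap}, this gives the assertions about supports in (ii).

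Expand $\Theta_k$ in a Fourier series on the cube centred at the origin with side $8b$. Its coefficients decay rapidly, uniformly in $k$.

\emph{Step 3: the other factors.} Let $\tau\notin\A$ and $l>k+h$. If $\tau$ splits no block of $\sigma$, then $|2^{-l}\xi_\tau|<\Lambda^{-1}$ for $|\eta|\le b$, by \eqref{gap}. In that case the whole term vanishes. Otherwise $\tau$ splits exactly one block $B$, and its factor is
\[
M_\tau^{k,l}(L'\zeta+2^{k-l}L\eta),\qquad \zeta=2^{-l}\xi_{\tau|B}.
\]
Let $\chi$ be smooth, equal to $1$ for $|\eta|\le2b$ and supported in $|\eta|\le3b$. On the same cube as before, expand in $\eta$:
\begin{align*}
\chi(\eta)M_\tau^{k,l}(L'\zeta+2^{k-l}L\eta)&=\sum_\mu M_{\tau,\mu}^{k,l}(\zeta)\,e(\mu\cdot\eta/8b),\\
\chi(\eta)M_\tau^{l}(L'\zeta)&=\sum_\mu M_{\tau,\mu}^{l}(\zeta)\,e(\mu\cdot\eta/8b).
\end{align*}
By \eqref{gap}, the coefficients are supported in $1/\Lambda'\le|\zeta|\le\Lambda'$. The two left sides differ by $O(2^{k-l}\|M_\tau\|_{R+1})$ in $C^R$. Integration by parts therefore gives
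\begin{equation}\label{coef}
\|M_{\tau,\mu}^l\|_{C^{R'}}+2^{l-k}\|M_{\tau,\mu}^{k,l}-M_{\tau,\mu}^l\|_{C^{R'}}
\lesssim(1+|\mu|)^{-D}\|M_\tau\|_{R'+D+1}.
\end{equation}

\emph{Step 4: the tails.} Let $\nu$ consist of the Fourier index for $\Theta_k$ and the indices $\mu_\tau$, $\tau\notin\A$. Let $\gamma_{\nu,k}$ be the corresponding coefficient of $\Theta_k$. The exponentials factor over the blocks, and we combine them with $\theta_B$ to define $\widehat{\phi^{\nu,B}}$. What remains also factors over the blocks. The factor for $B$ is
\[
\prod_{\tau\text{ splits }B}\ \sum_{l>k+h}M_{\tau,\mu_\tau}^{k,l}(2^{-l}\xi_{\tau|B}),
\]
and we let $U_{\nu,B,k}$ be the operator with this symbol. This proves \eqref{series}.

Suppose that $\PP_B\ne\emptyset$. Group the terms of this symbol according to their least scale $k'=k+j$, where $j>h$. For fixed $j$ we obtain the model family, indexed by $k'$, whose data are the pairs $(M_{\tau,\mu_\tau}^{k'-j,l},M_{\tau,\mu_\tau}^l)$. Let $V$ be the model family with data $(M_{\tau,\mu_\tau}^l,M_{\tau,\mu_\tau}^l)$, and let $W^j$ be the difference of the two families.

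Replacing one factor at a time expresses $W^j$ as a sum of $|\PP_B|$ model families. In each of them one partition carries the data
\[
\big(M_{\tau,\mu_\tau}^{k'-j,l}-M_{\tau,\mu_\tau}^l,\ 0\big),
\]
whose size is at most $2^{-j}$ times the right side of \eqref{coef}. This proves (i) and (iii).
\end{proof}

\section{Norms on sequences of functions}

We use the sequence norms of Frazier and Jawerth \cite{FJ}, which treat finite and infinite exponents together. Let $F=(F_k)_{k\in\Z}$ be a sequence of continuous functions. For a dyadic cube $Q$ of side $2^{-k}$, put $F_Q=\sup_Q|F_k|$. For $s\in\{1,2\}$ and $0<q<\infty$ define
\[
\|F\|_{q,s}=\Big\|\Big(\sum_QF_Q^s1_Q\Big)^{1/s}\Big\|_q,\qquad
\|F\|_{\infty,s}=\sup_P\Big(\frac1{|P|}\sum_{Q\subseteq P}F_Q^s|Q|\Big)^{1/s},
\]
where $P$ runs over dyadic cubes. For $0<q\le\infty$ put $\|F\|_{q,\infty}=\|\sup_QF_Q1_Q\|_q$. These quantities decrease as $s$ increases.

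For a bump $\phi$, let $s(\phi)=2$ if $\phi$ is lacunary and $s(\phi)=\infty$ otherwise. The \emph{spectrum} of a function is the support of its Fourier transform.

\begin{lemma}\label{seq}
Let $\phi$ be a bump and $h\ge0$ a fixed integer.

\textup{(a)} If $1/q=1/q_1+1/q_2$ and $1/s=1/s_1+1/s_2\le1$, then
\[
\|(F_kG_k)\|_{q,s}\lesssim\|F\|_{q_1,s_1}\|G\|_{q_2,s_2}.
\]

\textup{(b)} If $1<q\le\infty$, then $\|(\phi_k*f)\|_{q,s(\phi)}\lesssim\|f\|_q$.

\textup{(c)} Let $1<q\le\infty$. Suppose that $A_k$ has spectrum in $\{|\xi|\le C2^k\}$ and vanishes for all but finitely many $k$. Then
\[
\Big\|\Big(\phi_k*\sum_{l>k+h}A_l\Big)_k\Big\|_{q,s(\phi)}
+\sup_{j\ge0}\|(\phi_k*A_{k+j})_k\|_{q,2}\lesssim\|A\|_{q,1}.
\]

\textup{(d)} Let $0<q<\infty$, and let $Z_k$ be Schwartz functions, only finitely many of them nonzero. Then
\[
\Big\|\sum_kZ_k\Big\|_q+\Big\|\Big(\sum_{l<k-h}Z_l\Big)_k\Big\|_{q,\infty}
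+\sup_{j\ge0}\|(Z_{k-j})_k\|_{q,\infty}\lesssim\|Z\|_{q,1}.
\]
If $Z_k$ has spectrum in $\{C^{-1}2^k\le|\xi|\le C2^k\}$, the right side may be replaced by $\|Z\|_{q,2}$.

Once the support of $\widehat\phi$ is fixed, the constants are controlled by a Schwartz seminorm of $\phi$.
\end{lemma}

We postpone the proof to Section \ref{seqproof}.

\section{Estimates for the model operators}

Throughout this section $\PP$ is tame, $T$ has width $\Lambda$, $1<p_i\le\infty$, and $R$ is sufficiently large. We begin with the blocks that do not contain the output. There the root carries a function $f_r$, and only low frequencies of $f_rT_k$ are observed. At those frequencies the sum over $k$ converges absolutely.

\begin{proposition}\label{closed}
Suppose that $1/q=\sum_{i\in E}1/p_i<1$.

\textup{(a)} There are functions $A_k$, finitely many of them nonzero, with spectrum in $\{|\xi|\lesssim2^k\}$ and
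\[
\|A\|_{q,1}\lesssim\|T\|_R\prod_{i\in E}\|f_i\|_{p_i},
\]
such that $\varphi*(f_rT_k)=\varphi*A_k$ for every bump $\varphi$ with spectrum in $\{|\xi|\le c2^k\}$.

\textup{(b)} Let $U$ be a tail on $E$ of width $\Lambda$ and gap $h$, and let $\phi$ be a bump with spectrum in $\{|\xi|\le c2^h\}$. Then
\[
\big\|\big(\phi_k*(f_rU_k)\big)\big\|_{q,s(\phi)}\lesssim\|U\|_R\prod_{i\in E}\|f_i\|_{p_i}.
\]
\end{proposition}

\begin{proof}
We use induction on $|E|$. If $U_k$ is a pointwise product, (b) follows from Lemma \ref{seq}(b) and H\"older's inequality. This covers the case $|E|=1$, where there are no partitions.

For other tails, (b) follows from (a) on the same set. Apply (a) to $V$ and to the summands of $W^j$ in \eqref{tail}, obtaining sequences $A$ and $A^j$. The assumption on $\phi$ gives
\[
\phi_k*(f_rU_k)=\phi_k*\sum_{l>k+h}A_l+\sum_{j>h}\phi_k*A^j_{k+j}.
\]
The bound for $\|A^j\|_{q,1}$ contains the factor $2^{-j}$, so Lemma \ref{seq}(c) gives (b).

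To prove (a), take one term of \eqref{series} and suppress $\nu$. Its contribution to $f_rT_k$ is $\gamma_kG_k\cdot(f_rU_{B_0,k})$. Since $G_k$ has spectrum in $2^k\omega$, the frequencies $|\xi|\le c2^k$ of this product involve only the frequencies of $f_rU_{B_0,k}$ in $2^k\omega'$, where
\[
\omega'=-\omega+\{|\xi|\le c\}.
\]
Choose a bump $\phi^{B_0}$ with spectrum in $\{|\xi|\le c'2^h\}$ whose Fourier transform equals $1$ near $\omega'$. In the second alternative of Proposition \ref{decomp}(ii), choose it to be lacunary. We may then replace our term by
\[
A_k=\gamma_k\prod_{B\in\sigma}\phi^B_k*(f_{r_B}U_{B,k}).
\]
In both alternatives at least two of the bumps are lacunary. Every $B$ is smaller than $E$, so (b) applies to each factor, with width $\Lambda'$ and exponent $1/q_B=\sum_{i\in B}1/p_i$. Lemma \ref{seq}(a) bounds the product in the norm $\|\cdot\|_{q,1}$. Proposition \ref{decomp}(iii) allows us to sum over $\nu$.
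\end{proof}

We turn to the blocks that contain the output. In the next statement, $Y$ represents everything already constructed at lower scales.

\begin{proposition}\label{rooted}
Suppose that $\sum_{i\in B}1/p_i<1$ for every non-root block $B$ of every $\tau\in\PP$. Let $Y_k$ be bounded functions with spectrum in $\{|\xi|\le c2^k\}$, and let $0<q_0\le\infty$. If $q_0=\infty$, suppose also that each $\tau$ has an index $i$ outside its root block with $p_i<\infty$. Then
\[
\Big\|\sum_kY_kT_k\Big\|_q\lesssim\|Y\|_{q_0,\infty}\|T\|_R\prod_{i\ne r}\|f_i\|_{p_i},
\qquad \frac1q=\frac1{q_0}+\sum_{i\ne r}\frac1{p_i}.
\]
\end{proposition}

\begin{proof}
We again use induction on $|E|$ and consider one term of \eqref{series}. Put
\[
Z_k=\gamma_kY_kG_k,\qquad \frac1{q_1}=\frac1{q_0}+\sum_{i\notin B_0}\frac1{p_i}.
\]
The block $B_0$ lies in the root block of each $\tau\in\A$, so $q_1<\infty$. Every other block of $\sigma$ lies in a non-root block of some $\tau\in\A$. Thus Proposition \ref{closed}(b) applies to each factor of $G_k$, and Lemma \ref{seq}(a) gives
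\begin{equation}\label{Z}
\|Z\|_{q_1,s}\lesssim\sup_k|\gamma_k|\,\|Y\|_{q_0,\infty}
\prod_{B\ne B_0}\|U_B\|_{R'}\prod_{i\notin B_0}\|f_i\|_{p_i}
\end{equation}
for some $R'$, with a constant polynomial in $\nu$. Here $s=1$ in the first alternative of Proposition \ref{decomp}(ii), and $s=2$ in the second.

The spectrum of $Z_k$ lies in $\{|\xi|\le c'2^{k+h}\}$. In the second alternative it also lies in $\{|\xi|\ge c2^k\}$. In both cases, therefore, the three quantities in Lemma \ref{seq}(d), with exponent $q_1$, are bounded by the right side of \eqref{Z}.

It remains to estimate $\sum_kZ_kU_{B_0,k}$. If the tail is a pointwise product, we use the bound for $\|\sum_kZ_k\|_{q_1}$ and H\"older's inequality. Otherwise \eqref{tail} gives
\[
\sum_kZ_kU_{B_0,k}=\sum_l\Big(\sum_{k<l-h}Z_k\Big)V_l+\sum_{j>h}\sum_lZ_{l-j}W_l^j .
\]
The coefficients of $V_l$ and $W^j_l$ have spectrum in $\{|\xi|\le c'2^l\}$, and we have just bounded their $\|\cdot\|_{q_1,\infty}$ norms. Every non-root block of $\tau|B_0$ lies in a non-root block of $\tau$. The induction hypothesis therefore applies on $B_0$, with width $\Lambda'$ and with $q_1$ in place of $q_0$.

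The resulting bounds decay like $2^{-j}$ in $j$, and as fast as we wish in $\nu$. We sum them using the subadditivity of $\|\cdot\|_q^{\min(1,q)}$.
\end{proof}

Taking $Y_k\equiv1$ and $q_0=\infty$ proves Theorem \ref{modelthm}.

\section{Counterexamples}

We return to $E=\{0,\dots,n\}$. Factors $m_\tau$ that are not mentioned are identically $1$.

\subsection{Necessity of admissibility}
Assume \eqref{est}. Fix $\tau\in\PP$, with root block $B_0$, and a block $B_*\ne B_0$. Put $g_B=\prod_{i\in B\setminus\{0\}}f_i$. Let $\psi$ be a lacunary bump, and let $\phi\ge0$ be a bump with $\phi(0)>0$. The symbols
\[
\sum_{k=1}^J\pm\,\widehat\psi\big(2^k\xi(B_*)\big)\prod_{B\ne B_0,B_*}\widehat\phi\big(2^k\xi(B)\big)
\]
are uniformly bounded in $\M$. Khintchine's inequality, or a pointwise choice of signs if $p=\infty$, gives
\begin{equation}\label{square}
\Big\|\,g_{B_0}\Big(\sum_{k=1}^J|\psi_{-k}*g_{B_*}|^2\prod_{B\ne B_0,B_*}|\phi_{-k}*g_B|^2\Big)^{1/2}\Big\|_p
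\lesssim\prod_i\|f_i\|_{p_i}.
\end{equation}
Let $\varphi\in C_c^\infty$ be nonnegative and equal to $1$ on the unit ball.

Suppose first that $\sum_{i\in B_*}1/p_i\ge1$, and put $\beta=\sum_{i\notin B_*,\,i\ge1}1/p_i$. Choose $\psi(0)\ne0$. Take $f_i=\varphi$ for $i\in B_*$, and
\[
f_i(x)=(1+|x|^2)^{-d/(2p_i)}\varphi(2^{-J}x)
\]
for the other indices. The right side of \eqref{square} is $O(J^\beta)$. If $\delta$ is small, $k\le J$ is large and $|x|\sim\delta2^k$, the $k$th term shows that the function on the left is
\[
\gtrsim|x|^{-d(1+\beta)}\ge|x|^{-d/p}.
\]
Its norm is thus $\gtrsim J^{1/p}$. This is impossible, because $1/p>\beta$.

Suppose next that $p_i=\infty$ for all $i\notin B_0$. Let $u$ be a smooth function of $x_1$, equal to $0$ for $x_1\le0$ and to $1$ for $x_1\ge1$. Choose $\psi$ with $\int_{x_1<0}\psi\ne0$. Take $f_i=\varphi$ for $i\in B_0$, $f_i=u\,\varphi(\cdot/\rho)$ for one $i\in B_*$, and $f_i=\varphi(\cdot/\rho)$ otherwise. Let $\rho\to\infty$. On the unit ball, $\psi_{-k}*u$ tends uniformly to a nonzero constant as $k\to\infty$. The left side of \eqref{square} is therefore $\gtrsim J^{1/2}$, while the right side is bounded. This completes the proof of Theorem \ref{main}(a).

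\subsection{Transference}
We shall use a standard argument of de Leeuw type.

\begin{lemma}\label{transfer}
Let $T_m$ have norm $C$ for some exponents with $p<\infty$. Let $f_1,\dots,f_n$ be smooth and bounded by $1$. Assume either that they are trigonometric polynomials and $m$ is continuous at each tuple of their frequencies, or that $m$ is the Fourier transform of a finite measure. Then $F=T_m(f_1,\dots,f_n)$, defined in the natural way, satisfies
\[
\limsup_{\rho\to\infty}\ \rho^{-d}\int_{|x|\le\rho}|F|^p\lesssim C^p .
\]
\end{lemma}

\begin{proof}
Apply $T_m$ to the functions $f_i\varphi(\cdot/\rho)$. By dominated convergence, the result differs from $F\varphi(\cdot/\rho)^n$ by a function that tends uniformly to zero. The product of the norms of the inputs is $O(\rho^{d/p})$.
\end{proof}

\subsection{Two split blocks}
Suppose that $\tau$ splits two blocks $B,B'$ of $\sigma$, where $0\notin B$. Choose $a,a'\in B$ in different blocks of $\tau$, and likewise $b,b'\in B'$. All frequencies below lie on the first coordinate axis, and $x$ denotes the first coordinate.

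Let $w$ and $v$ be the following nonzero vectors: $w$ is the value of $\xi_\tau$ when $\xi_a=-\xi_{a'}=1$, and $v$ is the value of $\xi_\sigma$ when $\xi_a=-\xi_b=1$, all other frequencies being zero. Define $w'$ like $w$, using $b,b'$. After exchanging $b$ and $b'$ if necessary, $w'$ is not a positive multiple of $w$. Take any homogeneous symbols of degree zero with
\[
m_\sigma(\pm v)=\pm1,\qquad m_\tau(w')=\beta_0+\beta_1,\qquad m_\tau(w)=\beta_0-\beta_1,\qquad\beta_1\ne0.
\]

Let $J$ be a large multiple of $4$, let $K=J^{10}$, and put
\[
g(x)=\frac1J\sum_{|\nu|<J/4}\Big(1-\frac{4|\nu|}J\Big)e(\nu x),\qquad g_j(x)=g(x-j/J),\quad1\le j\le J.
\]
Then $g_j\ge0$ and $\sum_jg_j=1$. Define
\begin{align*}
f_a&=\sum_jg_j(x)\,e\big((K^{2j-1}+\tfrac12)x\big),& f_{a'}&=\sum_jg_j(x)\,e(-K^{2j-1}x),\\
f_b&=\sum_lg_l(x)\,e\big((K^{2l}-\tfrac12)x\big),& f_{b'}&=\sum_lg_l(x)\,e(-K^{2l}x),
\end{align*}
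and let $f_i=1$ for every other $i\in E$. All these functions are bounded by $1$ and have period $2$. Put $F=T_m(f_1,\dots,f_n)$, and let $I$ be the mean of $Ff_0$. We claim that
\begin{equation}\label{claim}
\|F\|_\infty\lesssim\log J\lesssim|I|.
\end{equation}

For the upper bound, expand $F$ into at most $J^4$ terms by choosing one summand from each input. Within a term the frequencies vary by $O(J)$, and the absolute values of the products of Fourier coefficients sum to at most $1$.

One of $a,a'$ lies in a non-root block of $\tau$. The sum over that block is, up to $O(J)$ and up to signs, an odd power of $K$ plus at most one even power. Thus $|\xi_\tau|\ge K/2$, and $m_\tau$ is constant on each term up to $O(J/K)$.

Since $\xi(B)\in\Z+\frac12$, on each term either $|\xi_\sigma|\ge K/2$ or $\frac12\le|\xi_\sigma|\le2J$. In the first case $m_\sigma$ is also constant up to $O(J/K)$. In the second case it agrees with a smooth truncation whose kernel has $L^1$ norm $O(\log J)$. The errors total $O(J^5/K)$. Taking absolute values and using $\sum_jg_j=1$ proves the upper bound. We have also shown that $m$ is continuous at all the frequencies that occur.

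For the lower bound, the total frequency can vanish only if $f_a,f_{a'}$ use the same index $j$ and $f_b,f_{b'}$ use the same index $l$. In that case
\[
\xi_\sigma=(\nu+\tfrac12)v\quad\text{for some }\nu\in\Z,\qquad
\xi_\tau=K^{2j-1}w+K^{2l}w'+O(J).
\]
Let $\epsilon_{jl}=1$ for $l\ge j$ and $\epsilon_{jl}=-1$ otherwise. Let $G(\nu)$ be the Fourier coefficients of $g^2$. Then
\[
I=\sum_\nu\sgn(\nu+\tfrac12)\,G(\nu)^2\sum_{j,l}(\beta_0+\beta_1\epsilon_{jl})\,e\big(\nu(l-j)/J\big)+O(1).
\]
The sequence $G$ is even and supported in $|\nu|<J/2$. It satisfies $0\le G\le1/J$, and $G(\nu)\gtrsim1/J$ for $|\nu|\le J/16$. The term $\nu=0$ is $O(1)$. For $0<|\nu|<J/2$, the inner sum equals
\[
\beta_1\Big(J+2i\sum_{t=1}^{J-1}(J-t)\sin\frac{2\pi\nu t}J\Big)=\beta_1J\Big(1+i\cot\frac{\pi\nu}J\Big).
\]
Consequently
\[
I=2i\beta_1J\sum_{0<\nu<J/2}G(\nu)^2\cot\frac{\pi\nu}J+O(1),
\]
which proves \eqref{claim}.

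By \eqref{claim}, the mean of $|F|^p$ is $\gtrsim(\log J)^p$. For $p\ge1$ this is H\"older's inequality, and for $p<1$ it follows from $|F|\le\|F\|_\infty^{1-p}|F|^p$. Lemma \ref{transfer} now proves Theorem \ref{main}(b).

The argument uses the two symbols only for $\frac12\le|\zeta|\le K^{2J+1}$. We may therefore truncate them smoothly to $O(J\log J)$ dyadic scales. After a dilation, this gives the lower bound in Theorem \ref{growth}(b).

\subsection{A cycle}
Suppose that $\G(\sigma,\tau)$ contains a cycle $B_1,C_1,\dots,B_t,C_t$, with $B_j\in\sigma$, $C_j\in\tau$ and indices taken modulo $t$. Choose $a_j\in B_j\cap C_j$ and $b_j\in B_{j+1}\cap C_j$. Put
\[
f_{a_j}(x)=e(2^{N-1}|x|^2),\qquad f_{b_j}(x)=e(-2^{N-1}|x|^2),
\]
and $f_i=1$ for every other $i\in E$.

Let $m_\sigma=\widehat{K_\sigma}$ and $m_\tau=\widehat{K_\tau}$ with Schwartz kernels. Write their variables as $y=(y_B)$ and $z=(z_C)$, and set the variables of the root blocks equal to zero. The operator $T_m$ integrates the product of the functions $f_i(x-y_B-z_C)$, where $i\in B\cap C$, against $K_\sigma(y)K_\tau(z)$. Since
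\[
\frac12\sum_j\Big(|x-y_{B_j}-z_{C_j}|^2-|x-y_{B_{j+1}}-z_{C_j}|^2\Big)
=\sum_jz_{C_j}\cdot(y_{B_j}-y_{B_{j+1}}),
\]
we obtain
\begin{equation}\label{chirp}
f_0(x)\,T_m(f_1,\dots,f_n)(x)=\int K_\sigma(y)\,m_\tau(2^N\mathcal Ly)\,dy .
\end{equation}
Here $(\mathcal Ly)_{C_j}=y_{B_{j+1}}-y_{B_j}$ for the non-root blocks $C_j$, and the other entries of $\mathcal Ly$ are zero. In particular $\mathcal L\ne0$.

Choose $u\in C_c^\infty$, vanishing near the origin, with $u\circ\mathcal L\not\equiv0$. The function $u\circ\mathcal L$ is bounded and nonconstant, so its Fourier transform is not supported at the origin. Hence there is a Schwartz function $\Phi$ such that $\widehat\Phi$ has compact support away from the origin and $\int\Phi\cdot(u\circ\mathcal L)\ne0$. For signs $\epsilon_k$ and a large constant $C$ put
\[
m_\sigma=\sum_{C\le k\le N-C}\epsilon_k\widehat\Phi(2^{-k}\cdot),\qquad
m_\tau=\sum_{C\le k\le N-C}\epsilon_ku(2^{k-N}\cdot).
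\]
These symbols are uniformly bounded in $\M$ and supported in $\{1\le|\zeta|\le2^N\}$. The average of \eqref{chirp} over all signs is $(N-2C+1)\int\Phi\cdot(u\circ\mathcal L)$. Lemma \ref{transfer} therefore gives $C_N(\PP)\gtrsim N$.

Conversely, each nontrivial factor allowed in the definition of $C_N$ has a kernel of $L^1$ norm $O(N)$. Minkowski's and H\"older's inequalities give $C_N(\PP)\lesssim N^{|\PP|}$. This proves Theorem \ref{growth}(c).

\section{Estimates for acyclic families}

We prove the upper bound in Theorem \ref{growth}(b). Discard the factors that are identically $1$, and write each remaining one as $\sum_lM_\tau^l(2^{-l}\xi_\tau)$, where $-2\le l\le N+2$. We shall repeatedly use the identity
\begin{equation}\label{dirichlet}
1_{l'\le l}=\int_0^1D(\theta)\,e\big(\theta(l-l')\big)\,d\theta,\qquad\|D\|_1\lesssim\log N,
\end{equation}
valid in this range of $l,l'$ for a modulated Dirichlet kernel $D$. The same holds with strict inequality.

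Split the product according to the order of the scales, breaking ties by a fixed rule. In one of the finitely many pieces, the partitions are listed as $\tau_1,\dots,\tau_t$ and their scales satisfy $l_1\le\dots\le l_t$, with some of the inequalities strict. Put $\sigma_s=\tau_1\wedge\dots\wedge\tau_s$.

By Lemma \ref{comb}(a), $|\xi_{\sigma_s}|\lesssim2^{l_s}$ on the support of the product. After inserting a smooth cutoff, we may therefore replace the $s$th factor by $\Theta_{s,l_s}(2^{-l_s}\xi_{\sigma_s})$. The functions $\Theta_{s,l}$ are uniformly smooth and supported in a fixed annulus.

Use \eqref{dirichlet} to remove the $t-1$ constraints on the scales. Then expand each $\Theta_{s,l}$ as in Step 2 of the proof of Proposition \ref{decomp}. Up to rapidly convergent sums, we are left with products over $s$ of symbols
\begin{equation}\label{tensor}
\sum_l\gamma_l\prod_{B\in\sigma_s,\ 0\notin B}\widehat{\phi^B}\big(2^{-l}\xi(B)\big),\qquad|\gamma_l|\le1,
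\end{equation}
in which some bump $\phi^{B_*}$ is lacunary.

For $B\ne B_*$ write $\widehat{\phi^B}(2^{-l}\xi)=\sum_{-2\le l'\le l}\psi_{l'}(\xi)$, where
\[
\psi_{-2}(\xi)=\widehat{\phi^B}(4\xi),\qquad
\psi_{l'}(\xi)=\widehat{\phi^B}(2^{-l'}\xi)-\widehat{\phi^B}(2^{1-l'}\xi)\quad(l'>-2).
\]
By \eqref{dirichlet},
\[
\widehat{\phi^B}(2^{-l}\xi)=\int_0^1D(\theta)e(\theta l)\mu_\theta(\xi)\,d\theta,\qquad
\mu_\theta=\sum_{l'=-2}^{N+2}e(-\theta l')\psi_{l'}.
\]
The symbols $\mu_\theta$ are uniformly bounded in $\M(\R^d)$, because $\psi_{l'}(0)=0$ for $l'>-2$. After these substitutions only the lacunary factor of \eqref{tensor} involves the summation in $l$. That sum is also uniformly bounded in $\M(\R^d)$.

We have used \eqref{dirichlet} at most $(t-1)+t(n-1)<n|\PP|$ times. Thus $m$ is a superposition, of total mass $O((\log N)^{n|\PP|})$, of symbols
\[
\prod_B\mu_B\big(\xi(B)\big),\qquad\mu_B\in\M(\R^d),
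\]
where $B$ runs over the non-root blocks of $\sigma_1,\dots,\sigma_t$. Any two of these blocks are nested or disjoint. The corresponding operator is therefore a composition of pointwise products and linear Mihlin multipliers. The multiplier $\mu_B$ acts on $L^{q_B}$, where $1/q_B=\sum_{i\in B}1/p_i\in(0,1)$. The Mihlin theorem and H\"older's inequality bound each composition, and Minkowski's inequality completes the proof of Theorem \ref{growth}.

\section{Proof of Lemma \ref{seq}}\label{seqproof}

Let $\mathsf M$ denote the Hardy--Littlewood maximal operator. Put
\[
P_kg(x)=\int\frac{2^{kd}|g(y)|}{(1+2^k|x-y|)^{2d+2}}\,dy .
\]
If $Q$ has side $2^{-k}$ and $x\in Q$, then
\begin{equation}\label{pointwise}
\sup_Q|\phi_k*g|\lesssim P_kg(x)\lesssim\mathsf Mg(x).
\end{equation}
If $P$ has side $2^{-k_P}$ and $k\ge k_P$, then
\begin{equation}\label{tails}
\int_PP_kg\lesssim\int|g(y)|\big(1+2^{k_P}\dist(y,P)\big)^{-d-1}dy .
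\end{equation}

(a) We follow \cite{FJ}. By monotone convergence we may assume that there are finitely many scales. There are sets $S_Q\subseteq Q$ with $|S_Q|\ge\frac34|Q|$ such that
\[
\|(F_Q1_{S_Q})\|_{L^q(\ell^s)}\lesssim\|F\|_{q,s}.
\]
We can take $S_Q=Q$ unless $q=\infty$ and $s<\infty$. In that case take
\[
S_Q=\Big\{x\in Q:\sum_{Q'\subseteq Q}F_{Q'}^s1_{Q'}(x)\le4\|F\|_{\infty,s}^s\Big\}.
\]
Chebyshev's inequality gives the bound on its measure. The norm bound follows by considering, for each $x$, the largest $Q$ with $x\in S_Q$.

Conversely, $\|F\|_{q,s}\lesssim\|(F_Q1_{S_Q})\|_{L^q(\ell^s)}$ for any sets $S_Q\subseteq Q$ with $|S_Q|\ge\frac12|Q|$. This is immediate for $q=\infty$. For $q<\infty$, use $1_Q\lesssim(\mathsf M1_{S_Q})^{1/t}$ with $t<\min(1,q)$, and the Fefferman--Stein vector-valued maximal inequality. Intersecting the sets for $F$ and $G$ reduces (a) to the ordinary H\"older inequality.

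(b) The bound for $s=\infty$ follows from \eqref{pointwise}. If $\phi$ is lacunary, write $\phi_k*f=\phi_k*\psi_k*f$ with a lacunary bump $\psi$. For $q<\infty$, use \eqref{pointwise} together with the Fefferman--Stein and Littlewood--Paley inequalities. For $q=\infty$, use $(P_kg)^2\lesssim P_k(|g|^2)$, \eqref{tails}, and the Carleson measure estimate
\[
\sum_{k\ge k_P}\int_P|\psi_k*f|^2\lesssim|P|\,\|f\|_{BMO}^2
\]
(see \cite{Gr}). In particular, in this last case $\|f\|_\infty$ may be replaced by $\|f\|_{BMO}$.

(c) Normalize $\|A\|_{q,1}=1$ and put $A=\sum_lA_l$. Suppose first that $q<\infty$. Then $\|\sum_l|A_l|\|_q\le1$, and \eqref{pointwise} gives the bound for $s(\phi)=\infty$. The Fefferman--Stein inequality gives
\begin{equation}\label{shift}
\|(\phi_k*A_{k+j})_k\|_{q,2}\lesssim1
\end{equation}
for every $j$. Also $\|A\|_q\le1$.

Suppose next that $q=\infty$. Then $\|A_l\|_\infty\le1$, and $\int_P\sum_{l\ge k_P}|A_l|\le|P|$ for every dyadic cube $P$. Hence $P_k(\sum_{l\ge k}|A_l|)\lesssim1$, which gives the bound for $s(\phi)=\infty$. By \eqref{tails}, the sequence in \eqref{shift} is bounded in $\|\cdot\|_{\infty,1}$, uniformly for $j$ bounded below. So \eqref{shift} holds for those $j$.

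Moreover $\|A\|_{BMO}\lesssim1$. Indeed, on any cube of side comparable to $2^{-k}$, the function $\sum_{l\ge k}|A_l|$ has bounded average. By Bernstein's inequality, the oscillation of $\sum_{l<k}A_l$ there is $\lesssim\sum_{l<k}2^{l-k}\lesssim1$.

Finally, let $\phi$ be lacunary and $1<q\le\infty$. There is a constant $C'$ such that $\phi_k*A_l=0$ for $l<k-C'$. Thus
\[
\phi_k*\sum_{l>k+h}A_l=\phi_k*A-\sum_{-C'\le j\le h}\phi_k*A_{k+j},
\]
and we conclude by (b) and \eqref{shift}.

(d) A dyadic cube lies in exactly one dyadic cube of each larger size. This gives the estimates by $\|Z\|_{q,1}$, and bounds the third quantity by $\|Z\|_{q,\infty}$.

Suppose now that the spectra lie in annuli. Separate the indices into finitely many residue classes, so that the annuli within a class are widely separated. Let $z$ be the sum of one class. Its partial sums have the form $\Psi_l*z$ for a fixed bump $\Psi$. The first two quantities are therefore bounded by the $L^q$ norm of a nontangential maximal function of $z$, and hence by $\|z\|_{H^q}$. The Littlewood--Paley characterization of the Hardy spaces gives
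\[
\|z\|_{H^q}\lesssim\Big\|\Big(\sum_l|Z_l|^2\Big)^{1/2}\Big\|_q,\qquad0<q<\infty,
\]
for finite sums of functions with spectra in dyadic annuli; see \cite[Sections 2.1 and 2.2]{Gr} or \cite{Tr}. The right side is at most $\|Z\|_{q,2}$, which proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{BZ} C. Benea and Y. Zhai, \emph{Multi-parameter flag Leibniz rules of arbitrary complexity in mixed-norm spaces}, arXiv:2107.01426.

\bibitem{CM} R. Coifman and Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57, 1978.

\bibitem{Fe} C. Fefferman, \emph{On the divergence of multiple Fourier series}, Bull. Amer. Math. Soc. 77 (1971), 191--195.

\bibitem{FJ} M. Frazier and B. Jawerth, \emph{A discrete transform and decompositions of distribution spaces}, J. Funct. Anal. 93 (1990), 34--170.

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, \emph{Global solutions for 2D quadratic Schr\"odinger equations}, J. Math. Pures Appl. 97 (2012), 505--543.

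\bibitem{Gr} L. Grafakos, \emph{Modern Fourier Analysis}, third edition, Springer, 2014.

\bibitem{Ke} R. Kesler, \emph{Unboundedness theorems for symbols adapted to large subspaces}, arXiv:1609.05954.

\bibitem{MT} A. Miyachi and N. Tomita, \emph{Estimates for trilinear flag paraproducts on $L^\infty$ and Hardy spaces}, Math. Z. 282 (2016), 577--613.

\bibitem{Mu1} C. Muscalu, \emph{Paraproducts with flag singularities I. A case study}, Rev. Mat. Iberoam. 23 (2007), 705--742.

\bibitem{Mu2} C. Muscalu, \emph{Flag paraproducts}, arXiv:0811.2395.

\bibitem{MTT} C. Muscalu, T. Tao and C. Thiele, \emph{A counterexample to a multilinear endpoint question of Christ and Kiselev}, Math. Res. Lett. 10 (2003), 237--246.

\bibitem{MTT2} C. Muscalu, T. Tao and C. Thiele, \emph{$L^p$ estimates for the biest II. The Fourier case}, Math. Ann. 329 (2004), 427--461.

\bibitem{Tr} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.

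\end{thebibliography}

\end{document}
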